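\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Sup}{{\sup}^+}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Hyp}[Thm]{Hypothesis}

\title{Operator-valued averages over convex bodies:\\
dimension-free maximal inequalities for every $p>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
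We consider averages of operator-valued functions over the dilates of a
symmetric convex body in $\R^n$. Hong, Wang and Wang proved a
noncommutative $L_p$ maximal inequality for them when $p>3/2$, with a
constant independent of the body and of the dimension. We prove it for
every $p>1$. The result holds more generally for every centered
log-concave measure and every trace-preserving action of $\R^n$ on a
semifinite von Neumann algebra. The proof compares the averages with
mixtures of Gaussian averages whose covariances come from the moment map.
The error is estimated by a noncommutative Fisher information and then
converted into an inequality between operators.
\end{abstract}

\section{Introduction}

The dependence of maximal inequalities on the dimension has been studied
since Stein \cite{St} showed that the Hardy--Littlewood maximal function
over Euclidean balls is bounded on $L_p(\R^n)$, $p>1$, uniformly in $n$.
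For arbitrary symmetric convex bodies, Bourgain \cite{B1,B2} and Carbery
\cite{Ca} obtained uniform bounds when $p>3/2$. The full range $p>1$ was
reached for $\ell_r$-balls, $r<\infty$, by M\"uller \cite{Mu}, for cubes by
Bourgain \cite{B3}, and recently for unconditional bodies in \cite{Un},
where the general case is recorded as open. A survey is given in
\cite{DGM}.

Our subject is the same question for functions whose values are matrices
or, more generally, operators. A family of positive operators usually has
no least upper bound. A maximal inequality then asserts that one operator
of controlled norm dominates the whole family \cite{Pi,Ju,JX}, and it
cannot be proved by choosing the best radius at each point. Mei \cite{Me}
established the operator-valued Hardy--Littlewood inequality, and Hong
\cite{Ho} made it dimension-free for Euclidean balls. The closest work to
ours is that of Hong, Wang and Wang \cite{HWW}. For all symmetric convex
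bodies, they prove dimension-free bounds for dyadic radii when $p>1$, and
for all radii when $p>3/2$. Their criterion gives smaller exponents if the
Fourier transform of the body satisfies bounds on higher radial
derivatives. These bounds already fail for the cube.

We settle the remaining range $1<p\le 3/2$, for all bodies (Theorem
\ref{main} and Corollary \ref{bodies}). Symmetry is not needed: it is
enough that the barycenter be at the origin. The scalar inequality is the
special case in which the operators are numbers.

The exponent $3/2$ is the limit of the usual Fourier estimates. Indeed,
they also hold for the uniform measure on the sphere of $\R^3$, whose
maximal function is unbounded for $p\le3/2$. We shall therefore use
convexity a second time, through the Monge--Amp\`ere equation of the
moment map. It allows us to replace a small dilation by a Gaussian noise
with random covariance. For a dilation of size $\delta$, the two averages
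dominate each other up to a factor $3$ and a positive error whose
$L_q$-norm, raised to the power $q$, is $O(\delta)$. This rate compensates
for the number of radii in a grid of mesh $\delta$.

Section 2 contains the setting and the standard facts that we use. In
Section 3 we introduce the information form and show how it produces
operator inequalities. Section 4 is devoted to the comparison between
dilation and Gaussian noise. The maximal inequalities are proved in
Section 5, successively for a grid of radii, for an interval of radii and
for all radii.

\section{The averages and their majorants}

We first describe the objects under study. Let $\cN$ be a von Neumann
algebra with a normal semifinite faithful trace $\varphi$. We write $L_p$
for the associated noncommutative space, with norm
$\|x\|_p=\varphi(|x|^p)^{1/p}$, and $L_p^+$ for its positive cone. Let
$(\alpha_x)_{x\in\R^n}$ be a weak$^*$ continuous group of trace-preserving
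$*$-automorphisms of $\cN$. It acts on $L_p$, $1\le p<\infty$, as a
strongly continuous group of positive isometries.

\begin{Hyp}\label{hyp}
({\bf Centered log-concavity.}) The probability measure $\mu$ on $\R^n$
has a log-concave density, and its barycenter is the origin.
\end{Hyp}

The averages are
\[
A_tg=\int\alpha_{tz}g\,\mu(dz),\qquad t\ge0.
\]
Composing $\alpha$ with a linear map, we may and do assume that $\mu$ is
isotropic, that is, its covariance is $\Id$.

\medskip\noindent{\bf Notation:} The letter $G$ denotes a standard
Gaussian vector in $\R^n$. For a positive semidefinite matrix $B$ we put
$H_Bg=\E[\alpha_{B^{1/2}G}\,g]$, and $P_s=H_{s\Id}$. A constant $C$
depends only on the exponents and numerical parameters fixed in the
argument. It never depends on $n$, $\mu$, $\cN$, $\alpha$ or $g$. When a
quantity is merely called bounded, no such uniformity is claimed.

\subsection{Maximal norms and Fourier bounds}

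For a family $(x_i)$ of self-adjoint elements of $L_p$, set
\[
\big\|\Sup_i x_i\big\|_p
=\inf\{\|a\|_p:\ a\in L_p^+,\ -a\le x_i\le a\text{ for all }i\}.
\]
This is the norm of the space $L_p(\cN;\ell_\infty)$ of Pisier and Junge,
restricted to self-adjoint families; see \cite[Section 2]{JX} and
\cite[Chapter 1]{HWW}.

\begin{Lem}\label{max}
Let $1<p<\infty$.\\
1) The infimum above is attained when finite. The maximal norm is the
supremum of those of the finite subfamilies, and it is lower
semicontinuous under weak convergence of each $x_i$.\\
2) For a countable family, $\|\Sup_i x_i\|_p^p\le\sum_i\|x_i\|_p^p$.\\
3) Let $T_i=\int\alpha_x\,\lambda_i(dx)$, where the $\lambda_i$ are finite
real measures. Let $1\le p_0<p<p_1\le\infty$ and
$1/p=(1-\theta)/p_0+\theta/p_1$. Suppose that
$\|\Sup_iT_ig\|_{p_k}\le M_k\|g\|_{p_k}$ for self-adjoint $g$ and $k=0,1$.
Then $\|\Sup_iT_ig\|_p\le2M_0^{1-\theta}M_1^\theta\|g\|_p$ for
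self-adjoint $g$.\\
4) For $g\in L_p^+$, one has
$\|\Sup_{j\in\mathbb Z}P_{4^j}g\|_p\le C\|g\|_p$.
\end{Lem}

\begin{proof}
1) Balls of $L_p$ are weakly compact and $L_p^+$ is weakly closed.

2) For a finite family, $(\sum_i|x_i|^p)^{1/p}$ is a majorant, because
$x\mapsto x^{1/p}$ is operator monotone. Then use 1).

3) This is the complex interpolation of the spaces $L_p(\cN;\ell_\infty)$
\cite[Proposition 2.5]{JX}. The factor $2$ accounts for real and imaginary
parts.

4) By \cite[Theorem 0.1 ii)]{JX}, the powers of a positive,
trace-preserving, symmetric contraction of $\cN$ satisfy the maximal
inequality in $L_p$, with a constant depending only on $p$. Apply this to
$P_{4^{-k}}$ and let $k\to\infty$.
\end{proof}

By the spectral theorem, $\alpha_x=\int e^{i\langle x,\xi\rangle}\Pi(d\xi)$
on $L_2$, for a projection-valued measure $\Pi$. Thus $A_t$ has multiplier
$\hat\mu(t\xi)$, where $\hat\mu(\xi)=\int e^{i\langle z,\xi\rangle}\mu(dz)$,
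and $H_B$ has multiplier $e^{-\langle B\xi,\xi\rangle/2}$. We shall use
Bourgain's estimates \cite{B1}
\begin{equation}\label{fourier}
|\hat\mu(\xi)|\le C|\xi|^{-1},\qquad
|\langle\xi,\nabla\hat\mu(\xi)\rangle|\le C.
\end{equation}
They do not require symmetry. The marginal of $\mu$ in a unit direction
has a log-concave density $f$ of mean $0$ and variance $1$. Hence $f$ is
unimodal and $f(x)\le Ce^{-|x|/C}$. It follows that $f$ and $xf$ have total
variation at most $C$, and an integration by parts gives \eqref{fourier}.

\subsection{Reduction to regular data}\label{regular}

This subsection is technical. It justifies the differentiations carried
out later.

We call $\mu$ \emph{regular} if it has density $e^{-V}$ on a bounded open
convex set $K$, where $V$ is convex and smooth, and $V$ and all its
derivatives are bounded on $K$. Every isotropic log-concave measure is a
weak limit of regular isotropic ones. To see this, convolve with a small
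Gaussian, condition on a large ball, and normalize by an affine map. Along
such a sequence each $A_tg$ converges weakly in $L_p$.

Let $\cS=L_1\cap\cN$, with norm $\|\cdot\|_1+\|\cdot\|_\infty$, and let
$\cS^+$ be its positive cone. We call $g$ \emph{regular} if $g=P_\eta g_0$
with $\eta>0$ and $g_0\in\cS^+$. Regular elements are dense in $L_p^+$.
By Lemma \ref{max} 1), it is therefore enough to prove a maximal
inequality for regular $\mu$ and regular $g$.

A Gaussian density depends smoothly, in $L_1(\R^n)$, on its mean and
covariance. Hence, for regular $g$, the map
\[
(x,B)\longmapsto\alpha_xH_Bg=\alpha_xH_{B+\eta\Id}\,g_0
\]
is smooth from $\R^n\times\{B>-\eta\Id\}$ into $\cS$. Each of its
derivatives is bounded on $\R^n\times\{B\ge0\}$. We write
$\partial_\xi g=\frac d{ds}\alpha_{s\xi}g|_{s=0}$ and
$\partial_i=\partial_{e_i}$. These operators commute with $\alpha_x$ and
$H_B$, and for a symmetric matrix $T$,
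\begin{equation}\label{heat}
\frac d{ds}H_{B+sT}\,g\Big|_{s=0}
=\frac12\sum_{i,j}T_{ij}\,\partial_i\partial_jH_Bg.
\end{equation}

\section{Information and domination}

We now introduce a way of measuring the speed of a path of positive
operators. An exponent $q\in(1,2)$ is fixed in this section and the next.

\subsection{The information form}

For $u\in\cS^+$ and $\theta\in[0,1]$, the map
$\Lambda_{u,\theta}\,y=\theta uy+(1-\theta)yu$ is a bounded positive
operator on the Hilbert space $L_2$.

\begin{Def}
For $u\in\cS^+$, self-adjoint $v\in\cS$ and $\eps>0$, put
\[
I_u^\eps(v)=\int_0^1
\big\langle(\Lambda_{u,\theta}+\eps)^{q-2}v,v\big\rangle_{L_2}\,d\theta.
\]
The \emph{information} $I_u(v)\in[0,\infty]$ is the increasing limit of
$I_u^\eps(v)$ as $\eps\downarrow0$.
\end{Def}

In the commutative case, $I_u(v)=\int u^{q-2}v^2$. In general, we use the
formula $x^{q-2}=c_q\int_0^\infty(x+s)^{-1}s^{q-2}ds$, where $c_q>0$, and
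the variational formula for the inverse of a positive operator. They give
\begin{equation}\label{var}
I_u^\eps(v)=c_q\int_0^1\!\!\int_0^\infty\sup_{y\in L_2}
\Big\{2\operatorname{Re}\varphi(y^*v)
-\langle\Lambda_{u,\theta}\,y,y\rangle-(s+\eps)\|y\|_2^2\Big\}
s^{q-2}\,ds\,d\theta.
\end{equation}
The convexity in the next lemma goes back to Lieb \cite{Li} and is the
basis of the matrix entropies of \cite{CT}. Proving it from a variational
formula follows Kosaki \cite{Ko}.

\begin{Lem}\label{jensen}
Let $X$ be a random vector in $\R^n$. Let $u\ge0$ and $v=v^*$ be random
elements of $\cS$ such that $\alpha_Xu$ and $\alpha_Xv$ are Bochner
integrable. Then
\[
I_{\E[\alpha_Xu]}\big(\E[\alpha_Xv]\big)\le\E[I_u(v)],
\]
and the same holds for $I^\eps$. No independence is assumed.
\end{Lem}

\begin{proof}
The expression in braces in \eqref{var} is affine and continuous in
$(u,v)$, so Jensen's inequality applies. Moreover
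$I^\eps_{\alpha_xu}(\alpha_xv)=I_u^\eps(v)$. Let $\eps\downarrow0$.
\end{proof}

\subsection{From information to operator inequalities}

For functions, a bound on $I_u(u')$ controls the increments of $u^{q/2}$
in $L_2$, and one can take powers of pointwise inequalities to return to
$u$. Powers larger than one do not preserve the order of operators. The
following proposition avoids them.

\begin{Pro}\label{dom}
1) For $u\in\cS^+$, self-adjoint $v\in\cS$ and $\eta>0$,
\[
\|(v-\eta u)_+\|_q^q\le C\eta^{q-2}I_u(v).
\]
2) Let $u:[r_0,r_1]\to\cS^+$ be a $C^1$ path. Suppose that
$I_{u(r)}(u'(r))\le\kappa(r)^2$ almost everywhere, where $\kappa\ge0$ and
$\ell=\int_{r_0}^{r_1}\kappa<\infty$. Then there is $w\in L_q^+$ such that
\[
u(r)\le3u(\tilde r)+w\quad\text{for all }r,\tilde r\in[r_0,r_1],
\qquad\|w\|_q^q\le C\ell^2.
\]
\end{Pro}

\begin{proof}
1) Replacing $v$ by $v/\eta$, we may assume $\eta=1$. Put $b=v-u$. In
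\eqref{var}, choose the spectral projection
$y=\mathbf 1_{(s+\eps,\infty)}(b)$, which has finite trace. The expression
in braces becomes
\[
2\varphi(yb)+\varphi(yu)-(s+\eps)\varphi(y)\ \ge\ \varphi(yb).
\]
Integration in $s$ gives
$I_u^\eps(v)\ge\frac{c_q}{q-1}\varphi\big(b\,(b-\eps)_+^{q-1}\big)$.
Let $\eps\downarrow0$.

2) Since $u(r)$ is bounded, $u'(r)=0$ at almost every point where
$\kappa(r)=0$. In particular we may assume $\ell>0$. Put
\[
\eta=\kappa/\ell,\qquad b=(u'-\eta u)_++(-u'-\eta u)_+ .
\]
The map $x\mapsto x_+$ is Lipschitz in $L_2$ and does not increase the
$L_1$-norm. It is thus continuous from the self-adjoint part of $\cS$ to
$L_q$, so $b$ is measurable. By 1),
$\|b(r)\|_q\le C\kappa(r)\ell^{2/q-1}$. Hence $w=3\int_{r_0}^{r_1}b$
satisfies $\|w\|_q\le C\ell^{2/q}$.

We have $\pm u'\le\eta u+b$. For $r\ge\tilde r$ this gives
\[
\frac d{dr}\Big(e^{-\int_{\tilde r}^r\eta}\,u(r)\Big)\le b(r).
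\]
Integrate, and use $\int_{r_0}^{r_1}\eta=1$ and $e<3$. For $r\le\tilde r$,
reverse the path.
\end{proof}

\subsection{Information under Gaussian smoothing}

For regular $u$, define the positive semidefinite $n\times n$ matrix
$J^\eps(u)$ by
\[
\langle J^\eps(u)\xi,\xi\rangle=I_u^\eps(\partial_\xi u),\qquad\xi\in\R^n.
\]
Let $F$ be given by $F(0)=F'(0)=0$ and $F''(x)=(x+\eps)^{q-2}$, and put
$\Phi(u)=\varphi(F(u))$. For $u\in\cS^+$ we have
\begin{equation}\label{Phi}
0\le\Phi(u)\le\frac{\|u\|_q^q}{q(q-1)},\qquad
\Phi''(u)(v,v)=I_u^\eps(v).
\end{equation}
The first assertion follows from $F''(x)\le x^{q-2}$. For the second, note
that $F(\zeta)/\zeta$ is holomorphic in $\operatorname{Re}\zeta>-\eps$, and
\[
\Phi(u)=\frac1{2\pi i}\oint\frac{F(\zeta)}\zeta\,
\varphi\big(u(\zeta-u)^{-1}\big)\,d\zeta
\]
for a contour around $[0,\|u\|_\infty]$. So $\Phi$ is smooth near $\cS^+$
in the self-adjoint part of $\cS$. The identity
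$\Phi''(u)(v,v)=\int_0^1\langle F''(\Lambda_{u,\theta})v,v\rangle\,d\theta$
holds for monomials by cyclicity of the trace. It passes to $F$ by uniform
polynomial approximation of $F(\zeta)/\zeta$ on a disc containing the
contour.

Part 1) of the next proposition is a version of de Bruijn's identity and
of the monotonicity of Fisher information \cite{Sta}.

\begin{Pro}\label{gauss}
Let $g$ be regular and put $\Psi(B)=\Phi(H_Bg)$. Let $B\ge0$, and let $T$
be a symmetric matrix.\\
1) One has $\Psi'(B)T=-\frac12\Tr\big(TJ^\eps(H_Bg)\big)$, and the matrix
$J^\eps(H_Bg)$ decreases as $B$ increases.\\
2) For every positive definite matrix $\tau$,
\[
\Psi''(B)(T,T)\le\Psi''(B)(\tau,T\tau^{-1}T).
\]
3) The increasing limit $J(u)=\lim_{\eps\downarrow0}J^\eps(u)$ is finite
for every regular $u$, and
\begin{equation}\label{budget}
\int_0^\infty\Tr J(P_sg)\,ds\le C\|g\|_q^q.
\end{equation}
\end{Pro}

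\begin{proof}
1) Let $u=H_Bg$. Differentiating $\Phi(\alpha_xu)=\Phi(u)$ twice in $x$
gives $\Phi'(u)\partial_i\partial_ju=-J^\eps(u)_{ij}$. Now use
\eqref{heat}. For $B'\ge0$, Lemma \ref{jensen} gives
$J^\eps(H_{B'}u)\le J^\eps(u)$.

2) By 1), $\Psi''(B)(Q,Q')\ge0$ whenever $Q,Q'\ge0$. Let $(f_i)$ be an
orthonormal eigenbasis of $\tau^{-1/2}T\tau^{-1/2}$, with eigenvalues
$b_i$, and put $Q_i=\tau^{1/2}f_if_i^{\top}\tau^{1/2}$. Then
\[
\tau=\sum_iQ_i,\qquad T=\sum_ib_iQ_i,\qquad T\tau^{-1}T=\sum_ib_i^2Q_i.
\]
The right side of the claimed inequality minus the left side therefore
equals
\[
\frac12\sum_{i,j}(b_i-b_j)^2\,\Psi''(B)(Q_i,Q_j)\ge0.
\]

3) By 1), $\int_0^\infty\Tr J^\eps(P_sg)\,ds\le2\Phi(g)$. Then
\eqref{budget} follows from \eqref{Phi} and monotone convergence. The
integrand is nonincreasing, so it is finite for all $s>0$. Every regular
element is of the form $P_sg$ with $s>0$ and $g$ regular.
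\end{proof}

\section{Comparison of dilation with Gaussian noise}

The purpose of this section is to compare an average of a given radius
with an average of slightly smaller radius followed by Gaussian smoothing.
Throughout, $\mu$ and $g$ are regular.

\subsection{The moment map}

We use the following known result. Existence is proved in \cite{BB,CK}.
The statement in this form, including the bound on the Hessian, is in
Klartag \cite[Section 1 and Theorem 1.1]{Kl}.

\begin{Thm}\label{moment}
Let $\mu$ be centered, log-concave and regular. There is a smooth convex
function $\psi$ on $\R^n$, tending to $+\infty$ at infinity, such that
$\nu(dy)=e^{-\psi(y)}dy$ is a probability measure and
$\nabla\psi:\R^n\to K$ is a diffeomorphism sending $\nu$ to $\mu$. It
satisfies
\begin{equation}\label{MA}
\log\det\nabla^2\psi=V(\nabla\psi)-\psi,\qquad
\Delta\psi\le2\sup_{z\in K}|z|^2.
\end{equation}
\end{Thm}

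Subscripts on $\psi$, $V$ and other scalar functions denote partial
derivatives. We regard
\[
Z=\nabla\psi,\qquad\tau=\nabla^2\psi,\qquad T_k=(\psi_{ijk})_{i,j},\qquad
R_{kl}=\Tr(\tau^{-1}T_k\tau^{-1}T_l)
\]
as random variables on $(\R^n,\nu)$, independent of $G$. Then $Z$ has law
$\mu$, both $Z$ and $\tau$ are bounded, $\tau$ is positive definite, and
$R\ge0$. Write $\tau^{-1}=(\psi^{ij})$, and sum over repeated indices.

The operator $\cL$ below and its action on $\tau$ are standard in this
subject \cite{Kol,Kl}; they were recently used for the thin-shell
inequality in \cite{ChK}. Differentiating \eqref{MA} gives
$\psi^{ij}\psi_{ijk}=V_i(Z)\psi_{ik}-\psi_k$. It follows that
\[
\cL f:=e^\psi\operatorname{div}\big(e^{-\psi}\tau^{-1}\nabla f\big)
=\psi^{ij}f_{ij}-V_i(Z)f_i.
\]
A second differentiation gives, with $\cL$ acting on each entry,
\begin{equation}\label{Ltau}
\cL\tau=R+\tau\,\nabla^2V(Z)\,\tau-\tau\ \ge\ R-\tau.
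\end{equation}
The inequality is where the convexity of $V$ enters. Finally, put
$S_c=\sum_k(\tau^{-1/2})_{ck}T_k$. The symmetry of $\psi_{ijk}$ in its
three indices gives
\begin{equation}\label{SR}
\sum_cS_c\tau^{-1}S_c=R.
\end{equation}

\begin{Lem}\label{cutoff}
Let $f$ be smooth and bounded on $\R^n$. Suppose that
$\cL f\ge\omega_1-\omega_2$, where $\omega_1,\omega_2$ are continuous,
$\omega_1\ge0$ and $\omega_2$ is bounded. Then
$\E[\omega_1]\le\E[\omega_2]$.
\end{Lem}

\begin{proof}
The function $\cL\psi=n-\langle\nabla V(Z),Z\rangle$ is bounded. Put
$\Gamma=\psi^{ij}\psi_i\psi_j$. An integration by parts against a
compactly supported Lipschitz function gives
\[
\E[\Gamma\mathbf 1_{\{\psi<2k\}}]=\E[(2k-\psi)_+\,\cL\psi]=O(k)
\qquad(k\to\infty).
\]
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and
to $0$ on $[2,\infty)$. The functions $\chi^{(k)}=\chi(\psi/k)$ have
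compact support and increase to $1$. Moreover
\[
\cL\chi^{(k)}=k^{-1}\chi'(\psi/k)\,\cL\psi+k^{-2}\chi''(\psi/k)\,\Gamma
\]
tends to $0$ in $L_1(\nu)$. Hence
$\E[\chi^{(k)}(\omega_1-\omega_2)]\le\E[f\,\cL\chi^{(k)}]\to0$, and
monotone convergence concludes the proof.
\end{proof}

Taking $f=\Tr\tau$ and using \eqref{Ltau}, we get $\E[\Tr R]<\infty$.
Since $\tau$ is bounded, the third derivatives of $\psi$ belong to
$L_2(\nu)$.

\subsection{The main estimate}

The matrix $R$ measures the variation of the covariance $\tau$. We show
that it is controlled, independently of the dimension, when it is paired
with the information that remains after smoothing by $\tau$.

\begin{Pro}\label{key}
For every $h>0$,
\[
\E\big[\Tr\big(R\,J(H_{h\tau}g)\big)\big]
\le\frac2{q(q-1)}\,\frac{\|g\|_q^q}h.
\]
\end{Pro}

\begin{proof}
Fix $\eps>0$, let $\Psi$ be as in Proposition \ref{gauss}, and put
\[
D(s,y)=\Psi(0)-\Psi(s\tau(y)),\qquad s\ge0.
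\]
Then $0\le D\le\Phi(g)$. Also
$D(s,y)/s=-\int_0^1\Psi'(\theta s\tau)\tau\,d\theta$ is smooth and bounded
on $[0,h]\times\R^n$, because $\tau$ is bounded. By the chain rule in $y$,
\[
\cL D=-s\,\Psi'(s\tau)(\cL\tau)-s^2\sum_c\Psi''(s\tau)(S_c,S_c).
\]
The linear form $-\Psi'(s\tau)$ is nonnegative on positive semidefinite
matrices, so \eqref{Ltau} applies to the first term. To the second term we
apply Proposition \ref{gauss} 2) and \eqref{SR}. This yields
\begin{align*}
\frac1s\,\cL D
&\ge-\Psi'(s\tau)R-s\,\Psi''(s\tau)(\tau,R)+\Psi'(s\tau)\tau\\
&=\frac\partial{\partial s}\big(-s\,\Psi'(s\tau)R-D\big).
\end{align*}
Thus the smooth bounded function $f=\int_0^hD(s,\cdot)\,ds/s$ satisfies
\[
\cL f\ge\frac h2\Tr\big(R\,J^\eps(H_{h\tau}g)\big)-D(h,\cdot).
\]
By Lemma \ref{cutoff},
$\frac h2\E[\Tr(R\,J^\eps(H_{h\tau}g))]\le\Phi(g)$. Use \eqref{Phi} and let
$\eps\downarrow0$.
\end{proof}

\subsection{Gaussian mixtures}

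It is now convenient to use the square of the radius as a parameter. For
$0<s\le t$, define
\[
N_{s,t}\,g=\E\big[\alpha_{\sqrt sZ}\,H_{(t-s)\tau}\,g\big],
\qquad\text{so that}\qquad N_{t,t}=A_{\sqrt t}.
\]
The cancellation in the next proof expresses the fact, observed by Fathi
\cite{Fa}, that $\tau$ is a Stein kernel of $\mu$.

\begin{Thm}\label{compare}
Let $1/2\le s<t$. There is $w\in L_q^+$ such that
\[
A_{\sqrt t}\,g\le3N_{s,t}\,g+w,\qquad
N_{s,t}\,g\le3A_{\sqrt t}\,g+w,\qquad
\|w\|_q^q\le C(t-s)\|g\|_q^q.
\]
\end{Thm}

\begin{proof}
Consider the $C^1$ path $u(r)=N_{r,t}\,g$, $r\in[s,t]$, in $\cS^+$. Fix
$r<t$, and put $h=t-r$ and $U=\alpha_{\sqrt rZ}H_{h\tau}g$. By
\eqref{heat},
\begin{align*}
u'(r)&=\frac1{2\sqrt r}\,\E[Z_k\,\partial_kU]
-\frac12\,\E[\tau_{ik}\,\partial_i\partial_kU],\\
\frac{\partial U}{\partial y_k}
&=\sqrt r\,\tau_{ik}\,\partial_iU
+\frac h2\,\psi_{ijk}\,\partial_i\partial_jU .
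\end{align*}
Since $Z_k=\psi_k$, we have $\E[Z_kW]=\E[\partial W/\partial y_k]$ for every
smooth bounded $\cS$-valued function $W$ with $\nu$-integrable
derivatives. Apply this to $W=\partial_kU$ and sum over $k$. The terms of
second order cancel, and we are left with
\begin{equation}\label{cubic}
u'(r)=\frac1{2\sqrt r}\,
\E\Big[\frac h2\,\psi_{ijk}\,\partial_i\partial_j\partial_kU\Big].
\end{equation}

We use half of the Gaussian noise to absorb two of the three derivatives.
Put $B=h\tau/2$ and $\tilde g=H_Bg$, and define
\[
X=\sqrt rZ+B^{1/2}G,\qquad
\tilde T_k=\tau^{-1/2}T_k\tau^{-1/2},\qquad
\xi_k=\langle\tilde T_kG,G\rangle-\Tr\tilde T_k .
\]
Let $\E_G$ denote integration in $G$ alone. Two Gaussian integrations by
parts give, for each $k$,
\[
\E_G\big[\xi_k\,\alpha_{B^{1/2}G}\,\partial_k\tilde g\big]
=(B^{1/2}\tilde T_kB^{1/2})_{ij}\,
\partial_i\partial_jH_B\,\partial_k\tilde g,
\qquad B^{1/2}\tilde T_kB^{1/2}=\frac h2\,T_k.
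\]
Together with \eqref{cubic}, this shows that
\[
u(r)=\E[\alpha_X\tilde g],\qquad
u'(r)=\frac1{2\sqrt r}\,\E[\alpha_X\,\partial_\xi\tilde g].
\]
We have $\E_G[\xi_k\xi_l]=2\Tr(\tilde T_k\tilde T_l)=2R_{kl}$. In
particular $\E|\xi|^2<\infty$, so both expectations are Bochner integrals
in $\cS$. Since $\tilde g$ does not depend on $G$, Lemma \ref{jensen} and
Proposition \ref{key} give
\[
I_{u(r)}(u'(r))\le\frac1{4r}\,\E\langle J(\tilde g)\xi,\xi\rangle
=\frac1{2r}\,\E\big[\Tr\big(R\,J(H_{h\tau/2}\,g)\big)\big]
\le\frac{C\|g\|_q^q}{t-r}.
\]
Proposition \ref{dom} 2) now applies with
$\ell^2\le C(t-s)\|g\|_q^q$.
\end{proof}

\noindent{\bf Example:} Isotropy was not used in this section. For the
uniform measure on $[-1,1]^n$, one finds
\[
\psi(y)=\sum_i2\log\big(2\cosh(y_i/2)\big),\qquad
\tau=\operatorname{diag}\Big(\frac{1-Z_i^2}2\Big),\qquad
R=\operatorname{diag}(Z_i^2).
\]
The noise in the $i$-th direction vanishes on the two faces orthogonal to
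it. Here $\E[\Tr R]=n/3$ grows with the dimension, whereas the bound of
Proposition \ref{key} does not.

\section{Maximal inequalities}

We now assemble the majorants. The advantage of $N_{s,t}$ over
$A_{\sqrt t}$ is that it depends smoothly on $t$, to every order and
uniformly in the dimension. This lets us pass from a grid of radii to a
much finer one.

\subsection{A grid of radii}

Let $\cG_\delta=[1,4]\cap\delta\mathbb Z$.

\begin{Pro}\label{grid}
Let $1<q<2$ and $\gamma>0$. There is $C=C(q,\gamma)$ such that, for all
integers $k\ge0$ and all $g\in L_q^+$,
\[
\Big\|\Sup_{t\in\cG_{2^{-k}}}A_{\sqrt t}\,g\Big\|_q
\le C2^{\gamma k}\|g\|_q.
\]
\end{Pro}

\begin{proof}
We may assume that $\mu$ and $g$ are regular and that $\|g\|_q=1$. Put
$M(\delta)=\|\Sup_{t\in\cG_\delta}A_{\sqrt t}\,g\|_q$. Fix integers
$d,m\ge2$ with
\[
d\ge2/\gamma,\qquad 2m(q-1)\ge d.
\]
Constants may depend on $d$ and $m$. Let $b\ge m$ be a power of $2$. We
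claim that
\begin{equation}\label{rec}
M(\delta/b)\le C\,M(\delta)+Cb^2
\qquad\text{for }\delta=b^{-j},\ 2\le j<d.
\end{equation}

Let $a$ be a majorant for the grid $\cG_\delta$, with
$\|a\|_q=M(\delta)$. Fix $t\in\cG_{\delta/b}$. Choose consecutive points
$t_1<\dots<t_m$ of $\cG_\delta$ with $t\in[t_1,t_m]$, and put
$s=t_1-b\delta$. Then $s\ge1/2$, and the numbers $t-s$ and $t_i-s$ lie in
$[b\delta,2b\delta]$. Let $c_1,\dots,c_m$ be the coefficients of Lagrange
interpolation at $t$ from these nodes. The nodes are equally spaced, so
$\sum_i|c_i|\le C$.

For a matrix $B\ge0$, consider
\[
Q_B=H_{(t-s)B}-\sum_{i=1}^mc_iH_{(t_i-s)B}.
\]
Its norm on $L_1$ is at most $C$. For $\lambda\ge0$, the $m$-th derivative
of $x\mapsto e^{-\lambda(x-s)}$ on $[t_1,t_m]$ is bounded in absolute value
by $\lambda^me^{-\lambda b\delta}\le m!\,(b\delta)^{-m}$. By the remainder
formula for interpolation, the norm of $Q_B$ on $L_2$ is at most
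$(m/b)^m$. Interpolating between $L_1$ and $L_2$, we obtain
\[
\|Q_Bg\|_q^q\le C(m/b)^{2m(q-1)}\le Cb^{-d}\le Cb\delta.
\]
This is uniform in $B$. Hence the self-adjoint element
\[
\rho=N_{s,t}\,g-\sum_ic_iN_{s,t_i}\,g=\E[\alpha_{\sqrt sZ}\,Q_\tau g]
\]
satisfies $\|\rho\|_q^q\le Cb\delta$.

Theorem \ref{compare} provides positive elements $w_0,\dots,w_m$, with
$\|w_i\|_q^q\le Cb\delta$, such that
\[
A_{\sqrt t}\,g\le3N_{s,t}\,g+w_0,\qquad
0\le N_{s,t_i}\,g\le3a+w_i\quad(1\le i\le m).
\]
Therefore
\[
A_{\sqrt t}\,g\le3\sum_i|c_i|(3a+w_i)+3|\rho|+w_0\le Ca+w^{(t)},
\]
where $w^{(t)}\ge0$ and $\|w^{(t)}\|_q^q\le Cb\delta$. There are at most
$4b/\delta$ points $t$. By Lemma \ref{max} 2), the $w^{(t)}$ have a common
majorant of norm at most $Cb^{2/q}$. This proves \eqref{rec}.

Counting the points gives $M(b^{-2})\le4b^2$. After $d-2$ applications of
\eqref{rec}, we get $M(b^{-d})\le Cb^2$. For large $k$, take
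$b=2^{\lceil k/d\rceil}$. Then $\cG_{2^{-k}}\subset\cG_{b^{-d}}$ and
$b^2\le4\cdot2^{\gamma k}$. The finitely many remaining values of $k$ are
covered by counting.
\end{proof}

\subsection{An interval of radii}

The small loss in Proposition \ref{grid} is absorbed by the gain available
in $L_2$.

\begin{Pro}\label{local}
For $1<p<2$, $j\in\mathbb Z$ and $g\in L_p^+$,
\[
\Big\|\Sup_{2^j\le t\le2^{j+1}}A_tg\Big\|_p\le C\|g\|_p.
\]
\end{Pro}

\begin{proof}
Rescaling the action, we may take $j=0$. For $t\in[1,4]$, let $\pi_kt$ be
the largest point of $\cG_{2^{-k}}$ not exceeding $t$. For $k\ge1$ put
\[
D_{k,t}=A_{\sqrt{\pi_kt}}-A_{\sqrt{\pi_{k-1}t}}.
\]
For fixed $k$ there are at most $4\cdot2^k$ such operators. By
\eqref{fourier}, each has norm at most $C2^{-k}$ on $L_2$. Fix
$q\in(1,p)$. For self-adjoint $f$, we apply Lemma \ref{max} 2) in $L_2$,
and Proposition \ref{grid} to $f_+$ and $f_-$ in $L_q$. This gives
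\[
\big\|\Sup_tD_{k,t}f\big\|_2\le C2^{-k/2}\|f\|_2,\qquad
\big\|\Sup_tD_{k,t}f\big\|_q\le C2^{\gamma k}\|f\|_q.
\]
Write $1/p=(1-\theta)/q+\theta/2$ and choose $\gamma=\theta/4$. By Lemma
\ref{max} 3), the corresponding bound in $L_p$ is $C2^{-\theta k/4}$,
which is summable. Since
$A_{\sqrt t}\,g=A_{\sqrt{\pi_0t}}\,g+\sum_{k\ge1}D_{k,t}\,g$ in $L_p$, and
$\cG_1$ has four points, adding the majorants proves the result.
\end{proof}

\subsection{All radii}

Passing from one interval to all radii is usually done by almost
orthogonality \cite{Ca}, or by its noncommutative version \cite{HWW}. Here
we use instead that the information is integrable over all scales, by
\eqref{budget}. For $k\ge1$, put
\[
A_t^{(k)}=A_tP_{4^{j-k}}\qquad\text{when }2^j\le t<2^{j+1},\ j\in\mathbb Z.
\]

\begin{Pro}\label{global}
1) For $1<q<2$ and $g\in L_q^+$,
\[
\Big\|\Sup_{t>0}A_t^{(k)}g\Big\|_q\le Ck^2\|g\|_q.
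\]
2) For self-adjoint $g\in L_2$,
\[
\Big\|\Sup_{t>0}\big(A_t^{(k+1)}-A_t^{(k)}\big)g\Big\|_2
\le C2^{-k/2}\|g\|_2.
\]
\end{Pro}

\begin{proof}
1) Assume that $\mu$ and $g$ are regular and that $\|g\|_q=1$. The
function $\iota(s)=\Tr J(P_sg)$ is nonincreasing, and
$\int_0^\infty\iota\le C$. We apply Proposition \ref{dom} 2) to two paths.

The first is $u(s)=P_sg$ on $[4^{j-k},4^j]$. With $\sigma=\sqrt{s/2}$, a
Gaussian integration by parts gives
\[
u(s)=\E[\alpha_{\sigma G}P_{s/2}\,g],\qquad
u'(s)=\frac1{2\sigma}\,\E[\alpha_{\sigma G}\,\partial_GP_{s/2}\,g].
\]
By Lemma \ref{jensen}, $I_{u(s)}(u'(s))\le\iota(s/2)/(2s)$. By the
Cauchy--Schwarz inequality,
$\ell^2\le k\int_{4^{j-k}}^{4^j}\iota(s/2)\,ds$. Almost every $s$ lies in
exactly $k$ of these intervals. We obtain $w_j\ge0$ with
\[
P_{4^{j-k}}g\le3P_{4^j}g+w_j,\qquad\sum_j\|w_j\|_q^q\le Ck^2.
\]

The second path is $u(t)=A_tP_{4^j}g$ on $[0,2^{j+1}]$. Its derivative is
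$\E[\alpha_{tZ}\,\partial_ZP_{4^j}g]$. Lemma \ref{jensen} and isotropy give
$I_{u(t)}(u'(t))\le\iota(4^j)$. We obtain $w'_j\ge0$ with
\[
A_tP_{4^j}g\le3P_{4^j}g+w'_j\quad(0\le t\le2^{j+1}),\qquad
\sum_j\|w'_j\|_q^q\le C\sum_j4^j\iota(4^j)\le C.
\]

Finally, Proposition \ref{local} gives $w''_j\ge0$ such that
$A_tw_j\le w''_j$ for $2^j\le t\le2^{j+1}$, and
$\|w''_j\|_q\le C\|w_j\|_q$. Since $A_t$ preserves the order,
\[
A_t^{(k)}g\le9P_{4^j}g+3w'_j+w''_j\qquad(2^j\le t<2^{j+1}).
\]
We conclude by Lemma \ref{max} 2) and 4).

2) Put $g_j=(P_{4^{j-k-1}}-P_{4^{j-k}})g$. The corresponding multiplier is
$\phi(2^{j-k}|\xi|)$, where $\phi(x)=e^{-x^2/8}-e^{-x^2/2}$. Let
$\tilde\phi(x)=(1+x^{-2})\phi(x)^2$, with $\tilde\phi(0)=0$, and put
\[
\beta_j^2=\int\tilde\phi(2^{j-k}|\xi|)\,\langle\Pi(d\xi)g,g\rangle.
\]
As $\tilde\phi(x)\le C\min(x^2,x^{-2})$, we have
$\sum_j\beta_j^2\le C\|g\|_2^2$. By \eqref{fourier}, for
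$2^j\le t\le2^{j+1}$,
\[
\|A_tg_j\|_2\le C2^{-k}\beta_j,\qquad
\Big\|\frac d{dt}A_tg_j\Big\|_2\le C2^{-j}\beta_j.
\]
Divide $[2^j,2^{j+1}]$ into $2^k$ equal intervals. On such an interval
$[t_0,t_1]$,
\[
\pm A_tg_j\le|A_{t_0}g_j|
+\int_{t_0}^{t_1}\Big|\frac d{dr}A_rg_j\Big|\,dr,
\]
and the right side has $L_2$-norm at most $C2^{-k}\beta_j$. By Lemma
\ref{max} 2), the square of the maximal norm is at most
$C\sum_j2^k4^{-k}\beta_j^2\le C2^{-k}\|g\|_2^2$.
\end{proof}

We can now state the main result.

\begin{Thm}\label{main}
For every $1<p<\infty$ there is a constant $C_p$, depending only on $p$,
with the following property. Let $n\ge1$, let $\mu$ satisfy Hypothesis
\ref{hyp}, and let $\alpha$ be a weak$^*$ continuous trace-preserving
action of $\R^n$ on a semifinite von Neumann algebra. For every
$g\in L_p^+$ there is $a\in L_p^+$ such that
\[
\int\alpha_{tz}g\,\mu(dz)\le a\quad\text{for all }t>0,\qquad
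\|a\|_p\le C_p\|g\|_p.
\]
\end{Thm}

\begin{proof}
Suppose first that $p<2$. Choose $q\in(1,p)$ and write
$1/p=(1-\theta)/q+\theta/2$. Proposition \ref{global} 1) extends to
self-adjoint elements by taking positive and negative parts. Together with
Proposition \ref{global} 2) and Lemma \ref{max} 3), it gives
\[
\Big\|\Sup_{t>0}\big(A_t^{(k+1)}-A_t^{(k)}\big)g\Big\|_p
\le Ck^2\,2^{-\theta k/2}\|g\|_p .
\]
These bounds are summable. The family $(A_t^{(1)}g)$ is controlled by
Proposition \ref{global} 1) with exponent $p$. For each $t$,
$A_t^{(k)}g\to A_tg$ in $L_p$. The sum of the majorants is therefore the
required element $a$.

For $p\ge2$, interpolate by Lemma \ref{max} 3) between the exponent $3/2$
and the trivial bound in $L_\infty$.
\end{proof}

\begin{Cor}\label{bodies}
Let $K\subset\R^n$ be a convex body with barycenter at the origin, for
instance a symmetric one. Let $\cM$ be a semifinite von Neumann algebra
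and let $1<p<\infty$. For every $f\in L_p(\R^n;L_p(\cM))$,
\[
\Big\|\Big(\frac1{|K|}\int_Kf(\,\cdot+tz)\,dz\Big)_{t>0}
\Big\|_{L_p(L_\infty(\R^n)\overline\otimes\cM;\,\ell_\infty)}
\le4C_p\|f\|_p.
\]
\end{Cor}

\begin{proof}
Apply Theorem \ref{main} to the translation action on
$L_\infty(\R^n)\overline\otimes\cM$ and the uniform measure on $K$. Then
write $f=f_1-f_2+i(f_3-f_4)$ with $f_l\ge0$ and $\|f_l\|_p\le\|f\|_p$.
\end{proof}

Because the constant does not depend on $n$, the theorem also applies with
infinitely many variables. As an illustration, let $\cN$ be the quantum
torus generated by unitaries $U_1,U_2,\dots$ with
$U_kU_l=e^{i\vartheta_{kl}}U_lU_k$, where $\vartheta$ is a real
antisymmetric matrix. For a finitely supported sequence $m$ of integers,
write $U^m=U_1^{m_1}U_2^{m_2}\cdots$. The canonical trace is given by
$\varphi(U^m)=\mathbf 1_{\{m=0\}}$.

\begin{Cor}
Let $Y=(Y_1,Y_2,\dots)$ be a random sequence whose finite-dimensional
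marginals satisfy Hypothesis \ref{hyp}. Define
$A_tU^m=\E[e^{it\langle m,Y\rangle}]\,U^m$, and let $1<p<\infty$.\\
1) The operators $A_t$ satisfy the conclusion of Theorem \ref{main}.\\
2) For every $g\in L_p$, $A_tg\to g$ bilaterally almost uniformly as
$t\to0$. That is, for each $\eta>0$ there is a projection $e$ with
$\varphi(1-e)<\eta$ and $\|e(A_tg-g)e\|_\infty\to0$.
\end{Cor}

\begin{proof}
1) A polynomial involves finitely many generators $U_1,\dots,U_n$. On it,
$A_t$ is the average of the action $\alpha_xU_k=e^{ix_k}U_k$, $k\le n$.
Thus $A_t$ extends to a contraction of $L_p$, and Theorem \ref{main}
applies to positive polynomials. These are dense in $L_p^+$, so Lemma
\ref{max} 1) gives the assertion.

2) We may assume that $g$ is self-adjoint. Choose self-adjoint polynomials
$g_k$ with $\|g-g_k\|_p\le4^{-k}$. By 1), there are $a_k\ge0$ with
$\pm(A_t-1)(g-g_k)\le a_k$ for all $t$, and $\|a_k\|_p\le C4^{-k}$. Put
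$e=\bigwedge_{k\ge k_0}\mathbf 1_{[0,2^{-k}]}(a_k)$. Then
$\varphi(1-e)\le C\sum_{k\ge k_0}2^{-kp}$, which is less than $\eta$ for
large $k_0$. Since $\|A_tg_k-g_k\|_\infty\to0$ as $t\to0$, we get
$\limsup_{t\to0}\|e(A_tg-g)e\|_\infty\le2^{-k}$ for every $k\ge k_0$.
\end{proof}

\begin{Rem}
The range of exponents in Theorem \ref{main} is optimal. The conclusion
fails for $p=1$, already for scalar functions and an interval of the real
line.
\end{Rem}

\section{Conclusion}

Operator-valued averages over the dilates of a centered convex body
satisfy a dimension-free maximal inequality in the whole range $p>1$. Two
facts make this possible. The moment map shows that a dilation of size
$\delta$ can be replaced by Gaussian noise along a path of information
length $O(\sqrt\delta)$. A path of small information length, in turn,
yields an inequality between its endpoints in the order of operators, with
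a small positive error.

The argument does not identify the optimal growth of $C_p$ as $p\to1$,
because the order of interpolation in Proposition \ref{grid} must increase
in that limit. It also gives no estimate of weak type $(1,1)$.

\begin{thebibliography}{99}
\small

\bibitem{BB} R.~J. Berman and B. Berndtsson, Real Monge--Amp\`ere equations
and K\"ahler--Ricci solitons on toric log Fano varieties, \emph{Ann. Fac.
Sci. Toulouse Math.} 22 (2013).

\bibitem{B1} J. Bourgain, On high dimensional maximal functions associated
to convex bodies, \emph{Amer. J. Math.} 108 (1986).

\bibitem{B2} J. Bourgain, On the $L^p$-bounds for maximal functions
associated to convex bodies in $\R^n$, \emph{Israel J. Math.} 54 (1986).

\bibitem{B3} J. Bourgain, On the Hardy--Littlewood maximal function for
the cube, \emph{Israel J. Math.} 203 (2014).

\bibitem{Ca} A. Carbery, An almost-orthogonality principle with
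applications to maximal functions associated to convex bodies,
\emph{Bull. Amer. Math. Soc.} 14 (1986).

\bibitem{CT} R.~Y. Chen and J.~A. Tropp, Subadditivity of matrix
$\varphi$-entropy and concentration of random matrices, \emph{Electron. J.
Probab.} 19 (2014).

\bibitem{ChK} Y. Chen and B. Klartag, Digesting the proof of the sharp
thin-shell inequality, arXiv:2607.23307 (2026).

\bibitem{CK} D. Cordero-Erausquin and B. Klartag, Moment measures,
\emph{J. Funct. Anal.} 268 (2015).

\bibitem{DGM} L. Deleaval, O. Gu\'edon and B. Maurey, Dimension free
bounds for the Hardy--Littlewood maximal operator associated to convex
sets, \emph{Ann. Fac. Sci. Toulouse Math.} 27 (2018).

\bibitem{Fa} M. Fathi, Stein kernels and moment maps, \emph{Ann. Probab.}
47 (2019).

\bibitem{Ho} G. Hong, The behavior of the bounds of matrix-valued maximal
inequality in $\R^n$ for large $n$, arXiv:1411.1245.

\bibitem{HWW} G. Hong, S. Wang and X. Wang, Pointwise convergence of
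noncommutative Fourier series, \emph{Mem. Amer. Math. Soc.} (2024);
arXiv:1908.00240.

\bibitem{Ju} M. Junge, Doob's inequality for non-commutative martingales,
\emph{J. Reine Angew. Math.} 549 (2002).

\bibitem{JX} M. Junge and Q. Xu, Noncommutative maximal ergodic theorems,
\emph{J. Amer. Math. Soc.} 20 (2007); arXiv:math/0505308.

\bibitem{Kl} B. Klartag, Logarithmically-concave moment measures I, in
\emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math.
2116, Springer (2014); arXiv:1309.2767.

\bibitem{Kol} A.~V. Kolesnikov, Hessian metrics, $CD(K,N)$-spaces, and
optimal transportation of log-concave measures, \emph{Discrete Contin.
Dyn. Syst.} 34 (2014).

\bibitem{Ko} H. Kosaki, Relative entropy of states: a variational
expression, \emph{J. Operator Theory} 16 (1986).

\bibitem{Li} E.~H. Lieb, Convex trace functions and the
Wigner--Yanase--Dyson conjecture, \emph{Adv. Math.} 11 (1973).

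\bibitem{Me} T. Mei, Operator valued Hardy spaces, \emph{Mem. Amer. Math.
Soc.} 188 (2007).

\bibitem{Mu} D. M\"uller, A geometric bound for maximal functions
associated to convex bodies, \emph{Pacific J. Math.} 142 (1990).

\bibitem{Pi} G. Pisier, Non-commutative vector valued $L_p$-spaces and
completely $p$-summing maps, \emph{Ast\'erisque} 247 (1998).

\bibitem{Sta} A.~J. Stam, Some inequalities satisfied by the quantities of
information of Fisher and Shannon, \emph{Information and Control} 2 (1959).

\bibitem{St} E.~M. Stein, Some results in harmonic analysis in $\R^n$, for
$n\to\infty$, \emph{Bull. Amer. Math. Soc.} 9 (1983).

\bibitem{Un} \emph{Dimension-free bounds for Hardy--Littlewood maximal
functions over unconditional convex bodies}, preprint, arXiv:2612.25621
(2026).

\end{thebibliography}
\end{document}
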